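\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Diffusive limits for random walks in the intrinsic metric\\ of stationary random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

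\begin{abstract}
Let $(G,\rho)$ be an ergodic stationary triangulation of the plane with bounded degrees. We prove that the random walk $\{X_n\}$ either has positive speed or satisfies an invariance principle in the graph metric:
\[
n^{-1/2}\,d_G(X_{\lfloor ns\rfloor},X_{\lfloor nt\rfloor})\ \Longrightarrow\ N(W_s-W_t),
\]
where $W$ is planar Brownian motion and $N$ is a deterministic seminorm. Nothing is assumed about volume growth, mixing, or an embedding. If $N\neq 0$, then $G$ has a translation-invariant drawing in $\R^2$ with square-integrable edge lengths.

The proof combines two results of wider scope. The first is a zero--one law for stationary graphs that are planar or have polynomial growth: diffusive behavior can only come from a Lipschitz function that converges to Brownian motion along the walk. The second shows that whenever the walk homogenizes to a non-degenerate limit, so does the graph metric. In particular, on an ergodic percolation cluster in $\Z^d$ with non-degenerate diffusivity, $\E[d_G(X_0,X_n)^2\mid G]/n$ converges in probability to a constant. This answers a question of Ganguly, Lee, and Peres for such clusters.
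\end{abstract}

\tableofcontents

\section{Introduction}

Donsker's theorem says more than that the random walk $\{X_n\}$ on $\Z^d$ travels distance of order $\sqrt n$ in $n$ steps. It identifies the walk at that scale as a Brownian motion, with graph distances given by the $\ell_1$ norm. On an arbitrary graph of polynomial growth one has only the Varopoulos--Carne bound $O(\sqrt{n\log n})$ \cite{Car85,Var85}.

Stationarity restores part of the picture. On a stationary random subgraph of $\Z^d$, the \emph{Euclidean} displacement of the walk has a Gaussian limit, possibly degenerate \cite{KV86,DFGW89}. The intrinsic metric $d_G$ is harder to handle. Ganguly, Lee, and Peres \cite{GLP17} proved that on a stationary graph of polynomial growth, the walk is at most diffusive in $d_G$ along a sequence of times. They showed that superdiffusive times can occur, and asked whether this can happen in $\Z^d$. They also showed that on a planar graph of bounded degree, the walk is either ballistic or, at each time, at most diffusive from some starting point.

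Their diffusive estimates are upper bounds. Here we ask which stationary graphs actually are diffusive, and what the walk on them converges to.

\paragraph{Random walk on stationary triangulations.}
All graphs are infinite, connected, simple, and locally finite, and they may carry marks. Given a random rooted graph $(G,\rho)$, let $\{X_n\}$ be the random walk with $X_0=\rho$, and put
\[
D_n=d_G(X_0,X_n),\qquad B_x(r)=\{y\in V_G: d_G(x,y)\le r\}.
\]
Probabilities are taken over both the graph and the walk.

\begin{definition}
$(G,\rho)$ is \emph{stationary} if $(G,X_1)$ has the law of $(G,X_0)$, and \emph{reversible} if $(G,X_1,X_0)$ has the law of $(G,X_0,X_1)$. It is \emph{ergodic} if every event that does not depend on the position of the root has probability $0$ or $1$.
\end{definition}

A \emph{triangulation of the plane} is a locally finite simplicial complex homeomorphic to $\R^2$. We regard its faces as part of the structure of $G$.

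\begin{theorem}\label{thm:main}
Let $(G,\rho)$ be an ergodic stationary triangulation of the plane with bounded degrees. Then either $\lim D_n/n>0$ almost surely, or there is a deterministic seminorm $N$ on $\R^2$ such that
\[
\Big(n^{-1/2}\,d_G(X_{\lfloor ns\rfloor},X_{\lfloor nt\rfloor})\Big)_{s,t\in[0,1]}\ \Longrightarrow\ \big(N(W_s-W_t)\big)_{s,t\in[0,1]}
\]
in the uniform topology, where $W$ is standard planar Brownian motion. In the second case all moments of $D_n/\sqrt n$ converge. If $N\ne0$, then $G$ has a Euclidean coordinate in $\R^2$ in the sense of Definition~\ref{def:euclid}.
\end{theorem}

Thus Brownian motion in a normed line or plane is the only non-trivial diffusive limit. In particular, $D_n$ cannot be of order $\sqrt n$ at some scales and $o(\sqrt n)$ at others.

Angel, Hutchcroft, Nachmias, and Ray \cite{AHNR18} divided unimodular planar maps into a hyperbolic and a parabolic class. Theorem~\ref{thm:main} splits the parabolic triangulations of bounded degree into Euclidean ones and subdiffusive ones. Subdiffusivity has been proved under volume growth hypotheses \cite{Lee21} (see also \cite{EL21}) and for specific random maps \cite{GH20}. Invariance principles such as \cite{GMS22} start from a given embedding and describe the embedded walk. Benjamini and Tim\'ar \cite{BT21} showed that every one-ended amenable unimodular planar graph has an invariant embedding in $\R^2$. This includes the subdiffusive ones, so the moment and non-degeneracy conditions in Definition~\ref{def:euclid} are essential.

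\paragraph{Percolation clusters.}
Consider a translation-invariant, ergodic bond percolation on $\Z^d$, $d\ge 2$, with a unique infinite cluster $G$. Condition on $0\in G$, bias by the degree of $0$, and root at $0$. Then $(G,\rho)$ is ergodic and reversible, and $X_n/\sqrt n$ converges in law to a centered Gaussian vector $Z$ \cite{DFGW89}.

\begin{theorem}\label{thm:perc}
If the covariance of $Z$ is invertible, then there is a norm $N$ on $\R^d$ such that, in probability,
\[
\tfrac1n\,\E\big[(D_n-N(X_n))^2\mid G\big]\to0
\qquad\text{and}\qquad
\tfrac1n\,\E\big[D_n^2\mid G\big]\to\E\,N(Z)^2 .
\]
\end{theorem}

So the diffusive estimate of \cite{GLP17} holds at all times for these clusters, with an asymptotic constant. The proof also gives a shape theorem, in probability, for the chemical distance (Lemma~\ref{lem:shape}). The usual shape theorems rely on independence or decoupling inequalities \cite{AP96,GM04,DRS14,CT16}, which are not needed here.

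\paragraph{A zero--one law.}
A \emph{decoration} of a reversible $(G,\rho)$ is a reversible marked graph that has the law of $(G,\rho)$ once the new marks are erased. A \emph{cocycle} is a random function $f:V_G\to\R^k$, defined up to an additive constant, whose increments $\nabla f(x,y)=f(y)-f(x)$ along edges are marks of a decoration and satisfy $\E|\nabla f(X_0,X_1)|^2<\infty$. Write $\Delta_nf=f(X_n)-f(X_0)$. For real $f$, the limit $\sigma(f)^2=\lim\frac1n\E(\Delta_nf)^2$ exists (Lemma~\ref{lem:kv}). Set
\[
\sigma_*=\sup\{\sigma(f): f\text{ is a real $1$-Lipschitz cocycle}\}.
\]
Call $(G,\rho)$ \emph{hyperfinite} if for every $\e>0$ it can be decorated by a partition into finite connected sets $F(x)\ni x$ with $\Pr(X_1\notin F(X_0))\le\e$.

\begin{theorem}\label{thm:zeroone}
Let $(G,\rho)$ be ergodic and reversible.
\begin{enumerate}
\item $\E D_n^2\ge\sigma_*^2n$ for every $n$, and there is a $1$-Lipschitz cocycle $f$ such that $\Delta_nf/\sqrt n$ converges in law to a centered Gaussian of variance $\sigma_*^2$.
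\item Suppose $\E\log|B_\rho(r)|=O(\log r)$ as $r\to\infty$. If $\sigma_*=0$, then $D_n/\sqrt n\to0$ in probability along a set of times of logarithmic density one.
\item Suppose $G$ is planar and hyperfinite. Then $\Pr(D_n>t\sqrt n)\le Ce^{-t^2/C}$ for all $n,t>0$, with $C$ universal. If $\sigma_*=0$, then $D_n/\sqrt n\to0$ in probability.
\end{enumerate}
\end{theorem}

Degrees may be unbounded here. In (2), reversibility already follows from stationarity, by a theorem of Lyons proved in \cite{GLP17}. Combining (1) and (3) with Lemma~\ref{lem:zerospeed} yields the following.

\begin{corollary}
On an ergodic stationary planar graph of bounded degree, exactly one of the following holds: $\E D_n^2\asymp n^2$, $\E D_n^2\asymp n$, or $\E D_n^2=o(n)$.
\end{corollary}

We do not prove a limit theorem for planar graphs with unbounded vertex or face degrees, or for clusters with singular covariance. Nor do we settle Erschler's related question for Cayley graphs, which asks whether diffusivity forces Shalom's property $H_{\mathrm{FD}}$ \cite[Question 1.5]{Ers16}.

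\subsection{Limit theorems via Euclidean coordinates}

Let $\omega$ denote an unrooted graph together with positions $\Psi:V_G\to\R^d$. The map $\Psi$ need not be injective, and edges may cross. Let $\tau_y\omega$ be obtained by subtracting $y$ from every position.

\begin{definition}\label{def:euclid}
Let $d\ge2$. A cocycle $\Psi:V_G\to\R^d$ on an ergodic decoration is a \emph{Euclidean coordinate} if the following two conditions hold.
\begin{enumerate}
\item The decoration is the Palm version of a translation-invariant probability measure $\Q$ on such $\omega$. That is, for some $\lambda\in(0,\infty)$,
\begin{equation}\label{eq:campbell}
\Q\Big[\sum_{x\in V_G}\deg(x)\,\zeta(\Psi(x))\,H(G,x)\Big]=\lambda\,\E[H(G,\rho)]\int_{\R^d}\zeta
\end{equation}
for all $\zeta\ge0$ and all functions $H\ge0$ of the rooted marked graph.
\item The matrix $\Sigma=\lim\frac1n\E[\Delta_n\Psi\,(\Delta_n\Psi)^{\mathsf T}]$ is invertible.
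\end{enumerate}
\end{definition}

Theorems~\ref{thm:main} and~\ref{thm:perc} reduce to the next two statements, which are proved in Sections~\ref{sec:homog} and~\ref{sec:tri}.

\begin{theorem}\label{thm:homog}
If $\Psi$ is a Euclidean coordinate, then there is a deterministic seminorm $N$ such that $(D_n-N(\Delta_n\Psi))/\sqrt n\to0$ in probability. If $\nabla\Psi$ is bounded, then also $\frac1n\E[(D_n-N(\Delta_n\Psi))^2\mid(G,\rho)]\to0$ in probability.
\end{theorem}

\begin{theorem}\label{thm:coord}
An ergodic, reversible, hyperfinite triangulation of the plane with bounded degrees and $\sigma_*>0$ has a Euclidean coordinate in $\R^2$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The ratio $D_n/n$ converges almost surely to a constant. Suppose that the constant is zero. By Lemma~\ref{lem:zerospeed}, $(G,\rho)$ is reversible and hyperfinite. Theorem~\ref{thm:zeroone}(3) then gives $\E\,d_G(X_i,X_j)^4\le C|i-j|^2$, so the rescaled metrics are tight by Kolmogorov's chaining argument. It also gives uniform integrability of every power of $D_n/\sqrt n$. We therefore need only identify the finite-dimensional limits.

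If $\sigma_*=0$, they vanish by Theorem~\ref{thm:zeroone}(3), and we take $N=0$. Otherwise, let $\Psi$ be given by Theorem~\ref{thm:coord} and $N_0$ by Theorem~\ref{thm:homog}. By stationarity, for fixed $s,t$,
\[
d_G(X_{\lfloor ns\rfloor},X_{\lfloor nt\rfloor})=N_0\big(\Psi(X_{\lfloor ns\rfloor})-\Psi(X_{\lfloor nt\rfloor})\big)+o(\sqrt n)\quad\text{in probability.}
\]
The finite-dimensional laws of $\Delta_{\lfloor nt\rfloor}\Psi/\sqrt n$ converge to those of $\Sigma^{1/2}W_t$ (Section~\ref{sec:mart}). Take $N=N_0\circ\Sigma^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perc}]
Shifting the cluster by an independent uniform vector in $[0,1)^d$ shows that $\Psi(x)=x$ is a Euclidean coordinate. Theorem~\ref{thm:homog} gives the first limit, and $N$ is a norm because $d_G$ dominates the $\ell_1$ distance. The second limit follows from the first and \eqref{eq:condclt}.
\end{proof}

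\subsection{From speed to geometry}

\paragraph{Extracting a Brownian coordinate.}
As in \cite{DLP13,GLP17}, random partitions provide Lipschitz functions that detect the displacement of the walk at one scale. We build them as cocycles and pass to a weak limit as the scale grows. A subadditivity property of reversible chains shows that the limit keeps its variance. Its harmonic part is a non-constant harmonic cocycle $h$.

\paragraph{Constructing the plane.}
On a triangulation, a counting argument in the style of Burton and Keane \cite{BK89} shows that almost every level set of $h$ is a single line. The square tiling associated with $h$ (see \cite{BSST40,BS96}) then covers $\R^2$ exactly once. Choosing a uniform point of the tiling as origin gives a translation-invariant law.

\paragraph{From flows to distances.}
Non-degeneracy supplies stationary flows in $d$ independent directions. Testing against them shows that rescaled Lipschitz functions on $G$ are strongly compact. The analytic step is the one behind Allard's strong constancy lemma \cite{All86}, in the form used by De Philippis and Rindler \cite{DR16}. An induction on scales turns compactness into a linear bound on distances, and the subadditive ergodic theorem then applies.

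\section{Martingales, partitions, and Lipschitz cocycles}

We use some standard facts about reversible graphs \cite{AL07,BC12,AHNR18}. Marks sampled by an isomorphism-equivariant rule that ignores the root form a decoration. Two decorations can be combined, conditionally independently given $G$. Reversible laws decompose into ergodic ones. An almost sure property of the root holds at every vertex. Finally, the mass transport principle holds: for non-negative isomorphism-invariant $M$,
\begin{equation}\label{eq:mtp}
\E\Big[\frac1{\deg\rho}\sum_xM(\rho,x)\Big]=\E\Big[\frac1{\deg\rho}\sum_xM(x,\rho)\Big],
\qquad
\E\sum_eM(e_0,e)=\E\sum_eM(e,e_0).
\end{equation}
In the second form, $e$ ranges over oriented edges and $e_0=(X_0,X_1)$.

\subsection{The harmonic part of a cocycle}\label{sec:mart}

Fix a decoration. Let $\cH$ be the Hilbert space of antisymmetric, isomorphism-invariant functions $\theta$ of the marked graph and an oriented edge, with $\langle\theta,\theta'\rangle=\E[\theta(e_0)\theta'(e_0)]$. Let $\cB\subseteq\cH$ be the closure of the gradients $\nabla\phi$, where $\phi$ is a bounded function of the rooted marked graph.

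Elements of $\cB$ sum to zero around cycles, so they are gradients of cocycles. Since $\langle\theta,\nabla\phi\rangle=-2\E[\phi(X_0)\theta(e_0)]$, we have $\theta\perp\cB$ if and only if $\sum_{y\sim x}\theta(x,y)=0$ at every vertex $x$. Hence every real cocycle splits as $f=h+g$, with $\nabla g\in\cB$ and $h$ harmonic. We call $h$ the \emph{harmonic part} of $f$. Put $\cE_n(f)=\E(\Delta_nf)^2$.

The next lemma is standard. Parts (a) and (b) belong to the theory of Kipnis and Varadhan \cite{KV86}, and (c) is the forward--backward martingale argument of \cite{LZ88,NPSS06}.

\begin{lemma}\label{lem:kv}
For every real cocycle $f=h+g$ and all $m,n\ge1$:
\begin{enumerate}
\item[(a)] $\cE_n(f)=n\|\nabla h\|^2+\cE_n(g)$ and $\cE_n(g)=o(n)$. In particular, $\sigma(f)=\|\nabla h\|$.
\item[(b)] $\cE_{mn}(f)\le m\,\cE_n(f)$.
\item[(c)] If $f$ is $1$-Lipschitz, then $\Pr(|\Delta_nf|\ge t+1)\le4e^{-t^2/16n}$ for $t>0$.
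\end{enumerate}
\end{lemma}

\begin{proof}
The transition operator $P$ is a self-adjoint contraction on square-integrable functions of the rooted marked graph, and $\cE_n(\phi)=2\langle\phi,(I-P^n)\phi\rangle$. Since $1-y^m\le m(1-y)$ on $[-1,1]$, the spectral theorem gives (b) for bounded $\phi$. By time reversal and the martingale property,
\[
\E[\Delta_nh\,\Delta_n\phi]=-2\E[\phi(X_0)\Delta_nh]=0.
\]
Both facts extend from $\phi$ to $g$, because $\cE_n(g-\phi)^{1/2}\le n\|\nabla g-\nabla\phi\|$. This proves the identity in (a), and then (b). Using (b),
\[
\cE_n(g)^{1/2}\le2\|\phi\|_\infty+\sqrt n\,\|\nabla g-\nabla\phi\|,
\]
so $\cE_n(g)=o(n)$.

For (c), write
\[
\Delta_{2m}f=\sum_{k}\big(f(X_{k+1})-Pf(X_k)\big)-\sum_k\big(f(X_{k-1})-Pf(X_k)\big),
\]
with both sums over odd $k<2m$. The first sum is a martingale with $m$ increments bounded by $2$. The second has the same law, by time reversal. Azuma's inequality gives $\Pr(|\Delta_{2m}f|\ge t)\le4e^{-t^2/32m}$, and one more step changes $f$ by at most $1$.
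\end{proof}

Let $\Psi$ be a vector-valued cocycle on an ergodic decoration, with coordinatewise harmonic part $\Phi$. By (a), the matrix in Definition~\ref{def:euclid} is $\Sigma=\E[\nabla\Phi(e_0)\nabla\Phi(e_0)^{\mathsf T}]$. The martingale $\Phi(X_n)$ has stationary ergodic increments, so it satisfies the invariance principle with covariance $\Sigma$. This holds conditionally on almost every rooted marked graph, and the conditional second moments converge as well (see \cite[\S2]{Bis11}). By (a), $\Psi$ has the same finite-dimensional limits as $\Phi$, and for every seminorm $N$,
\begin{equation}\label{eq:condclt}
\tfrac1n\E[N(\Delta_n\Psi)^2\mid(G,\rho)]\to\E\,N(\Sigma^{1/2}W_1)^2\quad\text{in probability.}
\end{equation}

Define $M_n=\sup\cE_n(f)$, where the supremum is over all real $1$-Lipschitz cocycles.

\begin{lemma}\label{lem:limit}
If $(G,\rho)$ is ergodic and reversible, then $M_n/n\to\sigma_*^2$. Moreover, some $1$-Lipschitz cocycle on an ergodic decoration has $\sigma(f)=\sigma_*$.
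\end{lemma}

\begin{proof}
Lemma~\ref{lem:kv}(a) gives $M_n\ge\sigma_*^2n$. Let $a=\limsup M_n/n$, and choose $n_j\to\infty$ and $1$-Lipschitz cocycles $f_j$ with $\cE_{n_j}(f_j)/n_j\to a$. For fixed $m$, Lemma~\ref{lem:kv}(b) gives
\[
\cE_{n_j}(f_j)^{1/2}\le\big(\lfloor n_j/m\rfloor\,\cE_m(f_j)\big)^{1/2}+m.
\]
Hence $\liminf_j\cE_m(f_j)\ge am$.

The marks $\nabla f_j$ lie in $[-1,1]$, so the laws of $(G,\nabla f_j,\rho)$ have a subsequential limit in the local topology. Reversibility and the vanishing of sums around cycles pass to the limit, and $\cE_m$ is the expectation of a bounded continuous function. The limit is thus a $1$-Lipschitz cocycle $f$ with $\cE_m(f)\ge am$ for all $m$. It follows that $a\le\sigma(f)^2\le\sigma_*^2$.

Because $(G,\rho)$ is ergodic, almost every ergodic component of this decoration is again a decoration of $(G,\rho)$. Since $\cE_n\le n$, bounded convergence shows that $\sigma(f)^2$ is the average of its values on the components. So almost every component attains $\sigma_*$.
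\end{proof}

\subsection{Partitions and the zero--one law}

The following device is familiar from metric embeddings \cite{Rao99,DLP13,GLP17}.

\begin{lemma}\label{lem:part}
Suppose $(G,\rho)$ is decorated by a partition $\cP$ into sets of diameter at most $R$. Then there is a $1$-Lipschitz cocycle $f$ such that, for all $n$ and $s$,
\[
\Pr\big(D_n>R,\ B_\rho(s)\subseteq\cP(\rho)\big)\le4\,\Pr(|\Delta_nf|>s).
\]
\end{lemma}

\begin{proof}
Give each class $S$ an independent fair bit $\alpha_S$, and let $f(x)=\alpha_{\cP(x)}\,d_G(x,V_G\setminus\cP(x))$. This function is $1$-Lipschitz. On the event in question, $X_0$ and $X_n$ lie in different classes. With conditional probability $\frac14$ their bits are $1$ and $0$, and then $f(X_0)>s$ and $f(X_n)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeroone}]
Part (1) follows from Lemmas~\ref{lem:kv}(a) and~\ref{lem:limit} and the central limit theorem above.

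For (2), we use a version of the partition in \cite{CKR01}. Give the vertices i.i.d.\ uniform labels, and group the vertices $x$ according to which vertex of $B_x(2s)$ has the least label. Classes have diameter at most $4s$. If the least label in $B_\rho(3s)$ belongs to $B_\rho(s)$, then $B_\rho(s)$ lies in one class. Given the graph, this has probability $|B_\rho(s)|/|B_\rho(3s)|$.

Put $\gamma(s)=\E\log|B_\rho(s)|$. For $K>1$, Lemma~\ref{lem:part} and Markov's inequality give
\begin{equation}\label{eq:onescale}
\Pr(D_n>4s)\le\Pr\big(|B_\rho(3s)|>K|B_\rho(s)|\big)+\frac{4KM_n}{s^2}
\le\frac{\gamma(3s)-\gamma(s)}{\log K}+\frac{4KM_n}{s^2}.
\end{equation}
Take $s=\kappa\sqrt n$ for fixed $\kappa>0$. The last term tends to zero by Lemma~\ref{lem:limit}. For $n\in[9^j,9^{j+1})$, the numerator of the other term is at most $\gamma(3^{j+2}\kappa)-\gamma(3^j\kappa)$, and $\sum1/n\le4$ over this range. Telescoping gives
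\[
\limsup_{m\to\infty}\frac1{\log m}\sum_{n\le m}\frac1n\Pr(D_n>4\kappa\sqrt n)\le\frac{C}{\log K},
\]
where $C$ depends only on the growth bound. Since $K$ and $\kappa$ are arbitrary, the numbers $\E\min(1,D_n/\sqrt n)$ have logarithmic mean zero. They therefore tend to zero along a set of logarithmic density one.

For (3), we use the theorem of Klein, Plotkin, and Rao \cite{KPR93,Rao99}: there is a universal $\e_0>0$ such that, for every $R$, every finite connected planar graph has a random partition into sets of diameter at most $R$ in which each ball of radius $\e_0R$ lies in one class with probability at least $\frac12$. Averaging over automorphisms makes its law equivariant. Apply it independently inside each class of a hyperfinite partition. Lemma~\ref{lem:part} gives
\[
\Pr(D_n>R)\le\Pr\big(B_\rho(\e_0R)\not\subseteq F(\rho)\big)+8\sup_f\Pr(|\Delta_nf|>\e_0R),
\]
with the supremum over $1$-Lipschitz cocycles.

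The first term can be made arbitrarily small. Indeed, the walk leaves $F(\rho)$ within $r$ steps with probability at most $r\e$, and it visits each vertex of $B_\rho(r)$ by then with a probability bounded below by a positive function of $(G,\rho)$. Hence
\[
\Pr(D_n>R)\le8\sup_f\Pr(|\Delta_nf|>\e_0R).
\]
Lemma~\ref{lem:kv}(c) now gives the tail bound. The right-hand side is also at most $8M_n/(\e_0R)^2$, so the last assertion follows from Lemma~\ref{lem:limit}.
\end{proof}

\subsection{Zero speed and hyperfiniteness}

The following fact is known; we indicate a short derivation.

\begin{lemma}\label{lem:zerospeed}
An ergodic stationary graph of bounded degree on which the walk has zero speed is reversible and hyperfinite.
\end{lemma}

\begin{proof}
Let $H_n$ be the expected entropy of $X_n$ given $(G,\rho)$. Benjamini and Curien \cite[\S\S3--4]{BC12} proved that, for bounded degrees, zero speed implies both reversibility and $H_n=o(n)$.

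By stationarity, $H_n-H_{n-1}$ is the expected mutual information of $X_1$ and $X_n$ given $(G,\rho)$. Let $p_n$ be the transition kernel and put $\nu_x=\frac1m\sum_{n=1}^mp_n(x,\cdot)$. The inequalities of Pinsker and Cauchy--Schwarz give
\[
\E\|\nu_{X_0}-\nu_{X_1}\|_1\le\sqrt{2H_m/m}+2/m\to0 .
\]
Give the vertices i.i.d.\ exponential variables $\eta_z$, and assign each $x$ to the vertex $z$ that minimizes $\eta_z/\nu_x(z)$. Two vertices $x,y$ are both assigned to $z$ with probability at least $\min(\nu_x,\nu_y)(z)/\sum_w\max(\nu_x,\nu_y)(w)$. So they are separated with probability at most $\|\nu_x-\nu_y\|_1$. The classes have diameter at most $2m$, and their connected components form the required partition.
\end{proof}

\section{Homogenization of the graph metric}\label{sec:homog}

In this section we prove Theorem~\ref{thm:homog}. Let $\Psi$ be a Euclidean coordinate with harmonic part $\Phi$. By \eqref{eq:campbell}, $\Q$ is ergodic and bounded sets contain finitely many vertices. Write $[y]$ for the vertex whose position is nearest to $y\in\R^d$. Ties are broken by i.i.d.\ labels, which do not affect ergodicity. Let $\Lambda_R=[-R,R]^d$, and let $\eta_L$ be the uniform probability density on $\Lambda_L$.

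We use the ergodic theorem in the following form \cite[Ch.~12]{DV08}. If $\mu$ is a stationary random measure or field with integrable total variation and mean density $\bar\mu$, then $\mu*\eta_L(0)\to\bar\mu$ in $L^1(\Q)$. Moreover, almost surely $\mu*\eta_L(R\,\cdot)\to\bar\mu$ vaguely as $R\to\infty$, for each fixed $L$.

\subsection{Compactness of Lipschitz functions}

\begin{lemma}\label{lem:compact}
There is a constant $C_0>0$ such that the following holds $\Q$-almost surely. Suppose $\kappa>0$, $R_j\to\infty$, and $u_j:V_G\to[0,1]$ is $(\kappa/R_j)$-Lipschitz. Then a subsequence of the functions $U_j(y)=u_j([R_jy])$ converges in $L^1_{\mathrm{loc}}(\R^d)$ to a $C_0\kappa$-Lipschitz function.
\end{lemma}

\begin{proof}
For an unoriented edge $e=\{x,x'\}$, let $\gamma_e$ be the uniform probability measure on the segment from $\Psi(x)$ to $\Psi(x')$. For $i\le d$ and $u:V_G\to[0,1]$, define
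\[
a_e^i=\nabla\Phi_i(x,x')\,\nabla\Psi(x,x')\in\R^d,\qquad
J^i[u]=\sum_e\frac{u(x)+u(x')}2\,a^i_e\,\gamma_e .
\]
By \eqref{eq:campbell}, the stationary measure $\sum_e|a_e^i|\gamma_e$ has finite intensity. The mean density of $J^i[1]$ is
\[
b^i=\tfrac\lambda2\,\E[\nabla\Phi_i(e_0)\nabla\Psi(e_0)],
\]
which is $\lambda/2$ times the $i$th column of $\Sigma$. Thus $b^1,\dots,b^d$ form a basis of $\R^d$. Since $\Phi_i$ is harmonic,
\[
\dv J^i[u]=\frac12\sum_x\sum_{x'\sim x}\nabla u(x,x')\,\nabla\Phi_i(x,x')\,\delta_{\Psi(x)} .
\]
If $u$ is $\ell$-Lipschitz, it follows that $|\dv J^i[u]|\le\ell\,m^i$, where $m^i=\frac12\sum_x\sum_{x'\sim x}|\nabla\Phi_i(x,x')|\,\delta_{\Psi(x)}$ is a stationary measure of finite intensity $\bar m^i$. For such $u$ we also have
\begin{equation}\label{eq:err}
\big|J^i[u]*\eta_L(y)-u([y])\,b^i\big|\le F^i_{L,\ell}(y),
\end{equation}
where
\[
F^i_{L,\ell}(y)=\big|J^i[1]*\eta_L(y)-b^i\big|+\sum_e|a_e^i|\,(\gamma_e*\eta_L)(y)\,\min\big\{1,\ \ell\,(1+d_G([y],e))\big\}.
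\]
This field is stationary and integrable, and it does not depend on $u$. As $G$ is connected, dominated convergence and the ergodic theorem give
\begin{equation}\label{eq:errsmall}
\lim_{L\to\infty}\lim_{\ell\to0}\Q[F^i_{L,\ell}(0)]=0.
\end{equation}

Fix a realization for which the almost sure ergodic theorem holds for all the fields $m^i*\eta_L$ and $F^i_{L,1/k}$, with $L,k\in\mathbb N$. Define
\[
A^i_j(y)=J^i[u_j]*\eta_{L_j}(R_jy)-U_j(y)\,b^i,\qquad g^i_j=\dv(U_jb^i+A^i_j).
\]
By \eqref{eq:err}, \eqref{eq:errsmall}, and a diagonal argument, we can let $L_j\to\infty$ so slowly that
\[
A_j^i\to0\ \text{ in }L^1_{\mathrm{loc}},\qquad |g_j^i|\le\kappa\,m^i*\eta_{L_j}(R_j\,\cdot)\to\kappa\,\bar m^i\ \text{ vaguely}.
\]
Each $A^i_j$ and $g^i_j$ is a locally bounded function. Taking linear combinations, we obtain
\begin{equation}\label{eq:grad}
\nabla U_j=\dv A_j+g_j ,
\end{equation}
where the matrix fields $A_j$ tend to $0$ in $L^1_{\mathrm{loc}}$, the vector fields $g_j$ are bounded in $L^1_{\mathrm{loc}}$, and every vague limit point of $g_j$ is a function bounded by $C_0\kappa$. Here $C_0$ depends only on the $b^i$ and $\bar m^i$.

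Let $\zeta$ be smooth and compactly supported. Then $\nabla(\zeta U_j)=\dv(\zeta A_j)+\tilde g_j$, where the $\tilde g_j$ are bounded in $L^1$ and supported in a fixed compact set. If $\Gamma$ is the fundamental solution of the Laplacian, then
\[
\zeta U_j=\sum_{k,l}\partial_k\partial_l\big(\Gamma*(\zeta A_j)_{kl}\big)+\sum_k(\partial_k\Gamma)*(\tilde g_j)_k .
\]
The operators $\partial_k\partial_l(\Gamma*\cdot)$ are of weak type $(1,1)$ \cite[Ch.~II]{Ste70}, so the first sum tends to zero in measure. The second sum is precompact in $L^1_{\mathrm{loc}}$, because $\nabla\Gamma\in L^1_{\mathrm{loc}}$. Thus a subsequence of $U_j$ converges locally in measure. Since $0\le U_j\le1$, it converges in $L^1_{\mathrm{loc}}$. By \eqref{eq:grad}, the gradient of the limit is bounded by $C_0\kappa$.
\end{proof}

\subsection{A linear bound on distances}

Compactness says that Lipschitz functions are concentrated, which by itself does not bound distances. To apply it we need a large set of small diameter, and we take one from the previous scale.

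\begin{lemma}\label{lem:linear}
There are a constant $C_1$ and a finite function $T(x)\ge1$ of the marked graph rooted at $x$ such that, almost surely,
\begin{equation}\label{eq:linear}
d_G(x,x')\le C_1\big(|\Psi(x)-\Psi(x')|+T(x)+T(x')\big)\qquad\text{for all }x,x'\in V_G.
\end{equation}
\end{lemma}

\begin{proof}
Fix a realization as in Lemma~\ref{lem:compact}, and put $\kappa=1/(4\sqrt d\,C_0)$. For $A\subseteq\R^d$ let $[A]=\{[y]:y\in A\}$. We claim that for every $\e>0$ and all large $R$, every $A\subseteq\Lambda_R$ with $|A|\ge2^{-d-1}|\Lambda_R|$ satisfies
\begin{equation}\label{eq:spread}
\big|\{y\in\Lambda_R:d_G([y],[A])\ge R/\kappa\}\big|\le\e|\Lambda_R| .
\end{equation}
If not, take counterexamples $(R_j,A_j)$ with $R_j\to\infty$, and let $u_j=\min\{1,\kappa\,d_G(\cdot,[A_j])/R_j\}$. Each $U_j$ equals $0$ on one subset of $\Lambda_1$ and $1$ on another, both of measure bounded below. The limit in Lemma~\ref{lem:compact} therefore has oscillation $1$ on $\Lambda_1$. But its oscillation there is at most $2\sqrt d\,C_0\kappa=\frac12$. This proves the claim.

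Choose $R_0$ so that \eqref{eq:spread} holds with $\e=\frac12$ for all $R\ge R_0$. Put $R_k=2^kR_0$, $A_0=\Lambda_{R_0}$, and
\[
A_{k+1}=\{y\in\Lambda_{R_{k+1}}:d_G([y],[A_k])<R_{k+1}/\kappa\}.
\]
By induction $|A_k|\ge\frac12|\Lambda_{R_k}|$, so \eqref{eq:spread} applies at every step and $|A_k|/|\Lambda_{R_k}|\to1$. Fix a vertex $x$. The set $[A_0]$ is finite, so it lies within some distance $t_0$ of $x$. Then $[A_k]$ lies within distance $t_0+2R_k/\kappa$ of $x$.

Given a large $R$, choose $k$ with $2R\le R_k<4R$. We find that the proportion of points $y\in\Psi(x)+\Lambda_R$ with $d_G(x,[y])\le9R/\kappa$ tends to $1$ as $R\to\infty$. Let $T(x)\ge1$ be the least integer such that this proportion is at least $\frac34$ for all integers $R\ge T(x)$.

Given $x,x'$, take $R=\lceil d\,|\Psi(x)-\Psi(x')|\rceil+T(x)+T(x')$. The cubes $\Psi(x)+\Lambda_R$ and $\Psi(x')+\Lambda_R$ share more than half of their volume. Hence some $[y]$ is within distance $9R/\kappa$ of both $x$ and $x'$, and \eqref{eq:linear} follows.
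\end{proof}

\subsection{The limiting seminorm}

For $y,z\in\R^d$, put $D(y,z)=d_G([y],[z])$ and $T_y=T([y])+|\Psi([y])-y|$. These are stationary under $\Q$, and
\begin{equation}\label{eq:linear2}
D(y,z)\le C_1(|y-z|+T_y+T_z).
\end{equation}
We know nothing about the tail of $T_0$, so we apply Kingman's theorem to induced systems. Similar devices are used in \cite{GM04,CT16}.

\begin{lemma}\label{lem:shape}
There is a deterministic seminorm $N\le C_1|\cdot|$ such that, for every $z\in\R^d$, we have $D(0,Rz)/R\to N(z)$ in $\Q$-probability as $R\to\infty$.
\end{lemma}

\begin{proof}
Fix $z$, and let $t$ be such that $\Omega_t=\{T_0\le t\}$ has positive probability. On $\Omega_t$, let $r_1<r_2<\cdots$ be the return times to $\Omega_t$ under $\tau_z$. The sequence $D(0,r_kz)$ is subadditive for the induced map. Its first term is integrable, by \eqref{eq:linear2} and Kac's lemma. The theorems of Kingman and Birkhoff show that $D(0,r_kz)/r_k$ converges almost surely on $\Omega_t$.

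The return times for $t$ form a subsequence of those for any larger threshold, so the limit $N_z(\omega)$ does not depend on $t$. Since $\Q(T_{nz}>t)=\Q(T_0>t)\to0$ as $t\to\infty$, we get $D(0,nz)/n\to N_z$ in probability. By \eqref{eq:linear2}, the variables $D(\lfloor R\rfloor z,Rz)$ are tight, so the convergence holds along real $R$.

For fixed $y$, the difference $|D(y,y+Rz)-D(0,Rz)|$ is at most $D(0,y)+D(Rz,Rz+y)$, which is tight. So $N_z$ is translation invariant, and by ergodicity it is a constant $N(z)$. Positive homogeneity is immediate. Symmetry and the triangle inequality follow from those of $D$ by stationarity, and the bound follows from \eqref{eq:linear2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homog}]
By \eqref{eq:campbell}, we may realize $(G,\rho)$ by sampling $(\omega,\rho)$ from the probability measure
\[
\lambda^{-1}\sum_{x:\,\Psi(x)\in[0,1)^d}\deg(x)\,\delta_x(d\rho)\,\Q(d\omega).
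\]
Its $\omega$-marginal is absolutely continuous with respect to $\Q$. Tightness and convergence in probability under $\Q$ therefore carry over. For every fixed $z$, Lemma~\ref{lem:linear} gives
\[
|D_n-D(0,\sqrt n\,z)|\le d_G(\rho,[0])+C_1\big(|\Psi(X_n)-\sqrt n\,z|+T(X_n)+T_{\sqrt nz}\big).
\]
The variables $T_{\sqrt nz}$ are tight, and $T(X_n)$ has the law of $T(\rho)$. With Lemma~\ref{lem:shape}, this yields
\[
\frac{|D_n-N(\Delta_n\Psi)|}{\sqrt n}\le2C_1\Big|\frac{\Delta_n\Psi}{\sqrt n}-z\Big|+o(1)\quad\text{in probability}.
\]
Since $\Delta_n\Psi/\sqrt n$ is tight, letting $z$ range over a finite fine net of a large ball proves the first assertion.

Now suppose that $\nabla\Psi$ is bounded. Choose $t$ with $\Pr(T(\rho)\le t)>0$. By ergodicity, the set $\{x:T(x)\le t\}$ is almost surely non-empty. Let $f$ be the graph distance to this set, which is a $1$-Lipschitz cocycle. Apply \eqref{eq:linear} to points of the set nearest to $X_0$ and to $X_n$. For a constant $C_2$, we get
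\[
D_n\le C_2\big(|\Delta_n\Psi|+|\Delta_nf|+f(\rho)+1\big).
\]
Let $Y_n=(D_n-N(\Delta_n\Psi))^2/n$. By Lemma~\ref{lem:kv}(c), applied to $f$ and to multiples of the coordinates of $\Psi$, the variables $Y_n\mathbf 1_{\{f(\rho)\le K\}}$ are uniformly integrable for each $K$. They tend to zero in probability, hence in $L^1$. Letting $K\to\infty$ shows that $\E[Y_n\mid(G,\rho)]\to0$ in probability.
\end{proof}

\section{Existence of Euclidean coordinates}\label{sec:tri}

We turn to Theorem~\ref{thm:coord}. Decorate $G$ with a $1$-Lipschitz cocycle satisfying $\sigma(f)>0$, let $h$ be its harmonic part, and add a uniformly random orientation of the plane. Pass to an ergodic component on which
\[
\sigma^2:=\E\,\nabla h(e_0)^2>0.
\]

\subsection{Level lines}

Extend $h$ affinely to each triangle. Let $\xi$ be uniform in $\R/\Z$, and consider the levels $c\in\xi+\Z$. The marks $h(x)-\xi \bmod 1$ form a decoration, and almost surely no vertex lies on a level.

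A level set meets a triangle in at most one segment, and this segment joins two sides. Its components are therefore simple closed curves or properly embedded lines. A closed curve would enclose finitely many vertices. If, say, $h>c$ just inside it, then some enclosed vertex has $h>c$ while all outside neighbors of enclosed vertices have $h<c$. This contradicts the maximum principle. So all components are \emph{lines}.

Call the components of the complement of all the lines \emph{strips}. Each line separates the plane and borders two strips, one above it and one below. Hence the incidence graph of lines and strips is a tree, which we denote by $\mathcal T$.

\begin{lemma}\label{lem:twolevels}
Almost surely, every strip $S\subseteq\{c<h<c+1\}$ is bordered by a line at level $c$ and by a line at level $c+1$.
\end{lemma}

\begin{proof}
Suppose no line at level $c+1$ borders $S$; the other case is symmetric. Then $S$ is a component of $\{h>c\}$, so it contains a vertex $x$. Run the walk from $x$ until the first time $\tau$ at which it is outside $S$. The process $c+1-h(X_{n\wedge\tau})$ is a non-negative martingale, so it converges. By the ergodic theorem, the squared increments of $h(X_n)$ have average $\sigma^2>0$. Hence $\tau<\infty$ almost surely. But $h(X_\tau)<c$, and Fatou's lemma gives
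\[
1<\E_x[c+1-h(X_\tau)]\le c+1-h(x)<1,
\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:notripod}
Almost surely, no strip is bordered by three distinct lines.
\end{lemma}

\begin{proof}
A \emph{tripod} consists of three arcs that share one endpoint, are otherwise disjoint, and run inside one strip to three distinct lines. A strip bordered by three lines contains a tripod. Fix $r$, and call a vertex $x$ a \emph{fork} if the triangles incident to $B_x(r)$ contain a tripod. It suffices to show that $\rho$ is almost surely not a fork.

Let $F$ be a finite set of vertices with edge boundary $\partial F$. We claim that
\begin{equation}\label{eq:forks}
\#\{\text{forks in }F\}\le C|\partial F|,
\end{equation}
where $C$ depends only on $r$ and the degree bound. Among the forks $x$ with $B_x(r+1)\subseteq F$, choose a maximal family with mutual distances greater than $2r+2$. Let $k$ be its size. Every fork in $F$ is within bounded distance of this family or of $\partial F$, so it is enough to prove $k\le8|\partial F|$.

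The chosen forks give $k$ disjoint tripods. Suppose a strip $S$ contains $k_S\ge1$ of them, and that these touch $m_S$ lines. On each such line, contract to a point an arc that contains all the points of contact. This produces a simple bipartite planar graph with $k_S+m_S$ vertices and $3k_S$ edges. Euler's formula gives $3k_S\le2(k_S+m_S)-4$, that is,
\[
k_S\le2(m_S-2).
\]
Let $\mathcal T'$ be the smallest subtree of $\mathcal T$ containing all lines touched by the $k$ tripods. Its leaves are among these lines, and $S$ has degree at least $m_S$ in it. So $\mathcal T'$ has at least $\sum_S(m_S-2)\ge k/2$ leaves.

Each of these lines is unbounded and meets a triangle with all three vertices in $F$. It must therefore meet a triangle that has a side in $\partial F$. There are at most $2|\partial F|$ such triangles. Lines cross a given triangle in parallel segments, so among any three lines meeting it, the middle one separates the other two in the plane. Hence a triangle meets at most two leaves of $\mathcal T'$. This gives $k/2\le4|\partial F|$, and \eqref{eq:forks} follows.

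Finally, add a hyperfinite partition with parameter $\e$ to the decoration. Averaging over its classes by \eqref{eq:mtp},
\[
\E\Big[\frac{\mathbf 1_{\{\rho\text{ is a fork}\}}}{\deg\rho}\Big]
\le C\,\E\Big[\frac{|\partial F(\rho)|}{\deg(\rho)\,|F(\rho)|}\Big]
=C\,\Pr(X_1\notin F(X_0))\le C\e .
\]
Let $\e\to0$.
\end{proof}

By the two lemmas, $\mathcal T$ is a bi-infinite path along which the levels increase by one. So each level in $\xi+\Z$ consists of exactly one line.

\begin{lemma}\label{lem:complete}
Almost surely, the sum of $|\nabla h|$ over the edges crossed by either half of any line is infinite.
\end{lemma}

\begin{proof}
Orient each line so that larger values of $h$ lie to its left, and fix a rational $\delta>0$. If a line crosses a last edge with $|\nabla h|\ge\delta$, let every edge that it crosses send unit mass to that last edge. (We orient edges in the direction of increasing $h$.) An edge $e$ is crossed by at most $|\nabla h(e)|+1$ lines, so the expected mass sent is finite. Such a last edge would receive infinite mass, so by \eqref{eq:mtp} none exists. The same argument applies to first edges. Every line crosses some edge with $\nabla h\neq0$. Hence, for some $\delta$, it crosses infinitely many edges with $|\nabla h|\ge\delta$ in each direction.
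\end{proof}

\subsection{The square tiling}

For an oriented edge $e$, let $L(e)$ and $R(e)$ be the faces to its left and right. Since $h$ is harmonic and the plane is simply connected, there is a function $h^*$ on faces, unique up to a constant, with
\[
h^*(R(e))-h^*(L(e))=\nabla h(e).
\]
For $e=(x,y)$, let $\square_e\subseteq\R^2$ be the product of the interval between $h^*(L(e))$ and $h^*(R(e))$ with the interval between $h(x)$ and $h(y)$. This is a square of area $\nabla h(e)^2$, and it does not depend on the orientation of $e$.

Along an oriented line, $h^*$ increases by $|\nabla h(e)|$ at each edge $e$ crossed. By Lemma~\ref{lem:complete}, the first intervals of the squares of these edges tile $\R$. Each level in $\xi+\Z$ has exactly one line, and $\xi$ is uniform. Fubini's theorem therefore gives, almost surely,
\begin{equation}\label{eq:tiling}
\sum_{e\text{ oriented}}\mathbf 1_{\square_e}=2\qquad\text{almost everywhere on }\R^2 .
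\end{equation}
From now on we forget $\xi$.

Let $k(x)$ be the average of $h^*$ over the faces incident to $x$, and put
\[
\Psi(x)=(k(x),h(x)).
\]
The increment $|\nabla k(x,y)|$ is at most the sum of $|\nabla h|$ over the edges at $x$ and $y$. Degrees are bounded, so $\Psi$ is a cocycle. The positions and the squares are defined up to a common translation.

\begin{lemma}\label{lem:palm}
$\Psi$ satisfies condition (1) of Definition~\ref{def:euclid}.
\end{lemma}

\begin{proof}
Let $\omega$ be the unrooted marked graph with positions $\Psi$. Define a probability measure by
\[
\Q[H]=\sigma^{-2}\,\E\int_{\square_{e_0}}H(\tau_y\omega)\,dy .
\]
This is unaffected by the common translation. For $z\in\R^2$ and $H\ge0$, \eqref{eq:tiling} and \eqref{eq:mtp} give
\[
2\sigma^2\,\Q[H\circ\tau_z]=\E\sum_e\int_{\square_e\cap(\square_{e_0}+z)}H(\tau_y\omega)\,dy
=\E\sum_e\int_{\square_{e_0}\cap(\square_e+z)}H(\tau_y\omega)\,dy=2\sigma^2\,\Q[H].
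\]
So $\Q$ is translation invariant. Writing $e^-$ for the initial vertex of $e$, the left-hand side of \eqref{eq:campbell} equals
\begin{align*}
\sigma^{-2}\,\E\sum_eH(G,e^-)\int_{\square_{e_0}}\zeta(\Psi(e^-)-y)\,dy
&=\sigma^{-2}\,\E\Big[H(G,\rho)\sum_e\int_{\square_e}\zeta(\Psi(\rho)-y)\,dy\Big]\\
&=2\sigma^{-2}\,\E[H(G,\rho)]\int\zeta .
\end{align*}
Thus \eqref{eq:campbell} holds with $\lambda=2/\sigma^2$.
\end{proof}

\subsection{Non-degeneracy}

It remains to show that the walk also diffuses in the direction of $k$. We do this with a discrete intersection pairing. For a real cocycle $g$, let $\bar g(F)$ be the average of $g$ over the three vertices of a face $F$, and define
\[
\theta_g(e)=\bar g(R(e))-\bar g(L(e)).
\]
Then $\theta_g\in\cH$. Its sum over the edges leaving any vertex telescopes to zero, so $\theta_g\perp\cB$.

\begin{lemma}\label{lem:cup}
For real cocycles $f,g$, we have $\langle\nabla f,\theta_g\rangle=-\langle\nabla g,\theta_f\rangle$. Moreover, $\langle\nabla h,\theta_k\rangle=\sigma^2$.
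\end{lemma}

\begin{proof}
By \eqref{eq:mtp}, the law of $(G,e_0)$ is preserved by reversing $e_0$, and also by moving $e_0$ to the next counterclockwise side of $L=L(e_0)$. Let $g_e$ be the average of $g$ over the endpoints of $e$. Using these two symmetries in turn, and then $\sum_{e\in\partial L}\nabla f(e)=0$, we get
\[
\langle\nabla f,\theta_g\rangle=-2\,\E\big[\nabla f(e_0)\,(\bar g(L)-g_{e_0})\big]
=\frac23\,\E\sum_{e\in\partial L}\nabla f(e)\,g_e .
\]
Here $\partial L$ is oriented counterclockwise. The identity $\nabla f(e)g_e+\nabla g(e)f_e=\nabla(fg)(e)$ proves antisymmetry.

The function $\psi=\bar k-h^*$ on faces involves no additive constant, and $\psi(L)$ is square integrable. We have $\theta_k(e)-\nabla h(e)=\psi(R(e))-\psi(L(e))$. The same symmetries give
\[
\langle\nabla h,\theta_k-\nabla h\rangle=-\frac23\,\E\Big[\psi(L)\sum_{e\in\partial L}\nabla h(e)\Big]=0.\qedhere
\]
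\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coord}]
In view of Lemma~\ref{lem:palm}, we need only show that $\Sigma$ is invertible. Suppose $(a,b)$ lies in its kernel. By Lemma~\ref{lem:kv}(a), $a\nabla k+b\nabla h\in\cB$. Lemma~\ref{lem:cup} gives $\langle\nabla h,\theta_h\rangle=0$ and $\langle\nabla k,\theta_h\rangle=-\sigma^2$. Pairing with $\theta_h$, which is orthogonal to $\cB$, therefore shows that $a=0$. Then $b\nabla h\in\cB$. Since $\nabla h$ is non-zero and orthogonal to $\cB$, we get $b=0$.
\end{proof}

\begin{thebibliography}{DFGW89}

\bibitem[AHNR18]{AHNR18}
O.~Angel, T.~Hutchcroft, A.~Nachmias, and G.~Ray.
Hyperbolic and parabolic unimodular random maps.
{\em Geom. Funct. Anal.}, 28:879--942, 2018.

\bibitem[AL07]{AL07}
D.~Aldous and R.~Lyons.
Processes on unimodular random networks.
{\em Electron. J. Probab.}, 12:1454--1508, 2007.

\bibitem[All86]{All86}
W.~K. Allard.
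An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled.
{\em Proc. Sympos. Pure Math.}, 44:1--28, 1986.

\bibitem[AP96]{AP96}
P.~Antal and A.~Pisztora.
On the chemical distance for supercritical Bernoulli percolation.
{\em Ann. Probab.}, 24:1036--1048, 1996.

\bibitem[BC12]{BC12}
I.~Benjamini and N.~Curien.
Ergodic theory on stationary random graphs.
{\em Electron. J. Probab.}, 17, no.~93, 2012.

\bibitem[Bis11]{Bis11}
M.~Biskup.
Recent progress on the random conductance model.
{\em Probab. Surv.}, 8:294--373, 2011.

\bibitem[BK89]{BK89}
R.~M. Burton and M.~Keane.
Density and uniqueness in percolation.
{\em Comm. Math. Phys.}, 121:501--505, 1989.

\bibitem[BS96]{BS96}
I.~Benjamini and O.~Schramm.
Random walks and harmonic functions on infinite planar graphs using square tilings.
{\em Ann. Probab.}, 24:1219--1238, 1996.

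\bibitem[BSST40]{BSST40}
R.~L. Brooks, C.~A.~B. Smith, A.~H. Stone, and W.~T. Tutte.
The dissection of rectangles into squares.
{\em Duke Math. J.}, 7:312--340, 1940.

\bibitem[BT21]{BT21}
I.~Benjamini and \'A.~Tim\'ar.
Invariant embeddings of unimodular random planar graphs.
{\em Electron. J. Probab.}, 26, 2021.

\bibitem[Car85]{Car85}
T.~K. Carne.
A transmutation formula for Markov chains.
{\em Bull. Sci. Math.}, 109:399--405, 1985.

\bibitem[CKR01]{CKR01}
G.~Calinescu, H.~Karloff, and Y.~Rabani.
Approximation algorithms for the 0-extension problem.
In {\em Proc. 12th SODA}, pages 8--16, 2001.

\bibitem[CT16]{CT16}
R.~Cerf and M.~Th\'eret.
Weak shape theorem for first passage percolation with infinite passage times.
{\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 52:1351--1381, 2016.

\bibitem[DFGW89]{DFGW89}
A.~De~Masi, P.~A. Ferrari, S.~Goldstein, and W.~D. Wick.
An invariance principle for reversible Markov processes. Applications to random motions in random environments.
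{\em J. Stat. Phys.}, 55:787--855, 1989.

\bibitem[DLP13]{DLP13}
J.~Ding, J.~R. Lee, and Y.~Peres.
Markov type and threshold embeddings.
{\em Geom. Funct. Anal.}, 23:1207--1229, 2013.

\bibitem[DR16]{DR16}
G.~De~Philippis and F.~Rindler.
On the structure of $\mathcal A$-free measures and applications.
{\em Ann. of Math.}, 184:1017--1039, 2016.

\bibitem[DRS14]{DRS14}
A.~Drewitz, B.~R\'ath, and A.~Sapozhnikov.
On chemical distances and shape theorems in percolation models with long-range correlations.
{\em J. Math. Phys.}, 55:083307, 2014.

\bibitem[DV08]{DV08}
D.~J. Daley and D.~Vere-Jones.
{\em An Introduction to the Theory of Point Processes, Vol.~II}.
Springer, second edition, 2008.

\bibitem[EL21]{EL21}
F.~Ebrahimnejad and J.~R. Lee.
On planar graphs of uniform polynomial growth.
{\em Probab. Theory Related Fields}, 180:955--984, 2021.

\bibitem[Ers16]{Ers16}
A.~Erschler.
Almost invariance of distributions for random walks on groups.
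arXiv:1603.01458, 2016.

\bibitem[GH20]{GH20}
E.~Gwynne and T.~Hutchcroft.
Anomalous diffusion of random walk on random planar maps.
{\em Probab. Theory Related Fields}, 178:567--611, 2020.

\bibitem[GLP17]{GLP17}
S.~Ganguly, J.~R. Lee, and Y.~Peres.
Diffusive estimates for random walks on stationary random graphs of polynomial growth.
{\em Geom. Funct. Anal.}, 27:596--630, 2017.

\bibitem[GM04]{GM04}
O.~Garet and R.~Marchand.
Asymptotic shape for the chemical distance and first-passage percolation on the infinite Bernoulli cluster.
{\em ESAIM Probab. Stat.}, 8:169--199, 2004.

\bibitem[GMS22]{GMS22}
E.~Gwynne, J.~Miller, and S.~Sheffield.
An invariance principle for ergodic scale-free random environments.
{\em Acta Math.}, 228:303--384, 2022.

\bibitem[KPR93]{KPR93}
P.~Klein, S.~Plotkin, and S.~Rao.
Excluded minors, network decomposition, and multicommodity flow.
In {\em Proc. 25th STOC}, pages 682--690, 1993.

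\bibitem[KV86]{KV86}
C.~Kipnis and S.~R.~S. Varadhan.
Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions.
{\em Comm. Math. Phys.}, 104:1--19, 1986.

\bibitem[Lee21]{Lee21}
J.~R. Lee.
Conformal growth rates and spectral geometry on distributional limits of graphs.
{\em Ann. Probab.}, 49:2671--2731, 2021.

\bibitem[LZ88]{LZ88}
T.~J. Lyons and W.~Zheng.
A crossing estimate for the canonical process on a Dirichlet space and a tightness result.
{\em Ast\'erisque}, 157--158:249--271, 1988.

\bibitem[NPSS06]{NPSS06}
A.~Naor, Y.~Peres, O.~Schramm, and S.~Sheffield.
Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces.
{\em Duke Math. J.}, 134:165--197, 2006.

\bibitem[Rao99]{Rao99}
S.~Rao.
Small distortion and volume preserving embeddings for planar and Euclidean metrics.
In {\em Proc. 15th Symposium on Computational Geometry}, pages 300--306, 1999.

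\bibitem[Ste70]{Ste70}
E.~M. Stein.
{\em Singular Integrals and Differentiability Properties of Functions}.
Princeton University Press, 1970.

\bibitem[Var85]{Var85}
N.~Th. Varopoulos.
Long range estimates for Markov chains.
{\em Bull. Sci. Math.}, 109:225--252, 1985.

\end{thebibliography}

\end{document}
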